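\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ee}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Total Loss of Regularity in Compressible Gas Dynamics]
{Total loss of regularity for compressible gas dynamics: The Cauchy problem on $\rr^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Euler equations of an ideal gas on $\rr^d$ are locally well posed in $H^s$ when $s>d/2+1$.
We prove that for $d\ge2$ no positive order of regularity survives below this exponent.
For generic data in $H^s$, $d/2<s<d/2+1$, no admissible weak solution belongs to
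$L^1(0,\tau;W^{\s,1}(B))$, for any $\s>0$, any $\tau>0$ and any ball $B$.
The corresponding a priori estimates fail already for smooth solutions that stay uniformly close to a constant state.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the Cauchy problem for an ideal gas in $d\ge2$ space dimensions,
\begin{equation}\label{euler}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p=0,\\
E_t+\dv\big((E+p)u\big)=0,
\end{cases}
\qquad E=\frac12\rho|u|^2+\frac{p}{\gamma-1},
\end{equation}
where $\gamma>1$. We describe the state by $U=(u,\Pi,\theta)$, with
\[
\Pi=\frac{\gamma}{\gamma-1}\,p^{1-1/\gamma},\qquad \theta=\frac{p^{1/\gamma}}{\rho},\qquad \kappa=\gamma-1 .
\]
The specific entropy is a multiple of $\log\theta$, and classical solutions satisfy
\begin{equation}\label{classical}
\begin{cases}
u_t+u\cdot\nabla u+\theta\nabla\Pi=0,\\
\Pi_t+u\cdot\nabla\Pi+\kappa\Pi\dv u=0,\\
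\theta_t+u\cdot\nabla\theta=0.
\end{cases}
\end{equation}
Fix a state $U_*=(0,\Pi_*,\theta_*)$ with $\Pi_*,\theta_*>0$. For $s>d/2$, let $\mathcal D^s$ be the open subset of
$U_*+H^s(\rr^d)$ on which $\Pi$ and $\theta$ are positive. The variables $(\rho,u,p)$ give the same set of data and the same topology.

When $s>d/2+1$, the problem is locally well posed in $\mathcal D^s$; see Kato \cite{Ka} and Majda \cite{Ma}.
Holmes, Keyfitz and T\i\u glay \cite{HKT,KT} showed, for $d=2$, that the data-to-solution map is not uniformly continuous.
Since classical solutions form shocks, a global theory needs a space of much rougher functions.
In one dimension that space is $BV$ \cite{Br}. To find its replacement in several dimensions is a long-standing problem, recalled in the introduction of \cite{HKT}.
Rauch \cite{Ra} proved that the total variation cannot be bounded by a multiple of its initial value unless the flux Jacobians commute.
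His theorem leaves room for spaces such as $H^\s$, $\s<1/2$, which contain shocks and are preserved by the linearization at a constant state.
It also leaves room for estimates that lose derivatives.

A bound on any fraction of a derivative would give compactness, and bounds of this kind have been postulated by analogy with Kolmogorov's theory.
Fjordholm, Lye, Mishra and Weber \cite{FLMW} prove convergence of numerical schemes under a scaling hypothesis on structure functions,
and Chen and Glimm \cite{CG} use a related hypothesis for the barotropic inviscid limit.
The wild solutions of De Lellis and Sz\'ekelyhidi \cite{DS} do not decide the matter, since they do not exclude a regular solution with the same data.

We show that no such bound holds. For $0<\s<1$ and a ball or cube $B$, let
\[
[f]_{\s,B}=\int_B\int_B\frac{|f(x)-f(y)|}{|x-y|^{d+\s}}\,dx\,dy
\]
be the $W^{\s,1}$ seminorm. Every Sobolev, Besov or H\"older space of positive order (with integrability exponent at least one), and also $BV$, embeds locally in some $W^{\s,1}$.
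Admissible weak solutions are defined in Section \ref{two}. They need not be bounded, and they include all entropy solutions with values in a compact subset of $\{\rho>0,\ p>0\}$.

\begin{theorem}\label{main}
Let $d\ge2$. Let $\mathcal D$ be one of the spaces $\mathcal D^s$, $d/2<s<d/2+1$, or their intersection with its Fr\'echet topology.
There is a dense $G_\delta$ set of data in $\mathcal D$ for which every admissible weak solution of \eqref{euler}, on any time interval $(0,\tau)$, satisfies
\[
\int_0^\tau[\rho(t)]_{\s,B}\,dt=\int_0^\tau[u(t)]_{\s,B}\,dt=\infty
\]
for all $\s\in(0,1)$ and all balls $B$.
\end{theorem}

Data in the intersection are locally $BV$, are H\"older continuous with every exponent less than one, and have gradient in $L^q$ for $2\le q<\infty$.
They may be taken as close to $U_*$ as we please.
Theorem \ref{main} is a nonexistence statement, and so it is unaffected by any further selection criterion.
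It also restricts approximation methods. Suppose that approximate solutions with such data are consistent with \eqref{euler} and the entropy inequality, and keep their values in a compact set of states.
Then they cannot be bounded in $L^1_tW^{\s,1}_{\rm loc}$, since a subsequence would converge to a solution that the theorem forbids.

We deduce Theorem \ref{main} from a result on smooth solutions, by which we mean solutions of \eqref{classical} with $U-U_*\in C^\infty([0,\tau];H^\infty)$ and $\Pi,\theta>0$.

\begin{theorem}\label{smooth}
Let $d\ge2$, $d/2<s<d/2+1$, $0<\s<1$ and $\delta>0$. Let $U_0\in\mathcal D^s$ and let $B$ be a ball.
There are $\tau\in(0,\delta)$ and smooth solutions $U^h$ on $[0,\tau]$, defined for all small $h>0$, such that
\[
\|U^h(0)-U_0\|_{H^s}+\sup_{0\le t\le\tau}\|U^h(t)-U_0\|_{L^\infty}<\delta ,
\]
the functions $\nabla p^h$ and $\dv u^h$ are bounded uniformly in $h$, and
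\[
\lim_{h\to0}\int_0^\tau[\rho^h(t)]_{\s,B}\,dt=\lim_{h\to0}\int_0^\tau[u^h(t)]_{\s,B}\,dt=\infty .
\]
\end{theorem}

Thus the loss involves no shock, implosion or vacuum. By Kato's theorem the exponent $d/2+1$ cannot be increased.
We do not treat the endpoint $s=d/2+1$, the isentropic system, or logarithmic moduli of continuity, and we make no claim about smooth data after their first singularity.

The solutions in Theorem \ref{smooth} contain long, thin Rayleigh--Taylor fingers.
In an accelerating gas we place an entropy layer of thickness $h$ whose gradient is of size $\log^2h$. Such a layer can be made small in $H^s$ because $s<d/2+1$.
It amplifies short waves by an arbitrarily large power of $1/h$, at a rate that does not depend on their frequency $\lambda$.
We follow one wave until its amplitude is $h^n$, where $n$ depends only on $d$, while $\lambda$ is an arbitrarily large power of $1/h$.

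The difficulty is that the velocity gradient is then almost of size $\lambda$. The fingers are subject to Kelvin--Helmholtz instability at this rate, so an expansion of finite order cannot be justified by the usual energy estimate.
We straighten the material surfaces along the fingers, which puts the system in a form where $\lambda$ appears only in a skew-adjoint operator with constant coefficients.
We then solve it in analytic norms, uniformly in $\lambda$. The norms include time derivatives, and this suppresses sound waves of frequency $\lambda$.

Several ingredients come from earlier work. Short-wave instability along particle paths is classical \cite{LH}.
The use of a sharp linear growth bound to control nonlinear terms follows Grenier \cite{Gr}.
Amplification of a fine density layer by a coarser one is used by C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM} for the forced Boussinesq system.
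Strong oscillations in gas dynamics and their instability were studied by Cheverry, Gu\`es and M\'etivier \cite{CGM}.
We borrow the fast variable from Joly, M\'etivier and Rauch \cite{JMR}, the semi-Lagrangian coordinates from Zakharov \cite{Za}, and the use of analyticity against Kelvin--Helmholtz instability from Sulem, Sulem, Bardos and Frisch \cite{SSBF}.

The closest precedent for Theorem \ref{main} is the total loss of regularity found by Alberti, Crippa and Mazzucato \cite{ACM} for the linear continuity equation, where the velocity can be prescribed.
For the compressible Euler equations, An, Chen and Yin \cite{ACY3,ACY2} proved ill-posedness in $H^2(\rr^3)$ and $H^{7/4}(\rr^2)$ by instantaneous shock formation, and Deng and Shao \cite{DeS} obtained $H^2(\rr^3)$ norm inflation for irrotational flow.
The positive results below $d/2+1$, such as \cite{DLMS}, require extra regularity of the vorticity and entropy.
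For incompressible models, norm inflation in supercritical spaces is proved in \cite{CX,Luo}, and instantaneous loss of part of the regularity in \cite{CMO,JMO}.
Loss of derivatives for supercritical wave and Schr\"odinger equations goes back to \cite{AC,Le}.

Section \ref{two} collects two stability lemmas and the properties of the analytic norms. Both theorems are proved in Section \ref{three}.

\section{Preliminary Results and Notation}\label{two}

Throughout, $m=d+2$. Put $\mathbf w=(\rho,\mathbf m,S)=(\rho,\rho u,\rho\log\theta)$, so that $p=(\rho e^{S/\rho})^\gamma$, and let
\[
\mathbf f(\mathbf w)=(\rho u,\ \rho u\otimes u+pI,\ Su).
\]
Smooth solutions satisfy $\mathbf w_t+\dv\mathbf f(\mathbf w)=0$. For $\rho>0$, the energy $E(\mathbf w)$ has a positive definite Hessian and $E_S>0$.
Since $E$ is conserved by smooth solutions, the matrices $D^2E\,D\mathbf f_i$ are symmetric. For any function $\phi$ of the state we write
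\[
\phi(\mathbf w|\tilde{\mathbf w})=\phi(\mathbf w)-\phi(\tilde{\mathbf w})-D\phi(\tilde{\mathbf w})(\mathbf w-\tilde{\mathbf w}).
\]

An \emph{admissible weak solution} with data $\mathbf w_0$ is a measurable triple $(\rho,u,\theta)$, with $\rho\ge0$ and $\inf\theta>0$, such that $\mathbf w$ and $\mathbf f(\mathbf w)$ are locally integrable on $[0,\tau)\times\rr^d$,
\begin{equation}\label{weak}
\mathbf w_t+\dv\mathbf f(\mathbf w)=(0,0,\mu),\qquad \mathbf w|_{t=0}=\mathbf w_0
\end{equation}
in the sense of distributions for some measure $\mu\ge0$, and for almost every $t$
\begin{equation}\label{energy}
\int E(\mathbf w(t)|\mathbf w_*)\,dx+E_S(\mathbf w_*)\,\mu\big([0,t]\times\rr^d\big)\le\int E(\mathbf w_0|\mathbf w_*)\,dx .
\end{equation}
Here $\mathbf w_*$ corresponds to $U_*$, and \eqref{energy} says that the total energy, less that of the background, does not increase.
An entropy solution with values in a compact set of states satisfies $\p_tE(\mathbf w|\mathbf w_*)+\dv\mathbf q=-E_S(\mathbf w_*)\mu$ with $|\mathbf q|\le CE(\mathbf w|\mathbf w_*)$.
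Integration over large truncated cones shows that it is admissible.

The first lemma is the relative energy estimate of Dafermos \cite{Da} and DiPerna \cite{Di}.

\begin{lemma}\label{ws}
Let $\tilde{\mathbf w}$ be a smooth solution on $[0,\tau]$, and let $\mathbf w$ be an admissible weak solution with $\theta\ge c>0$. Then, for almost every $t$,
\[
\int E(\mathbf w|\tilde{\mathbf w})(t)\,dx\le C(\tilde{\mathbf w},c)\int E(\mathbf w_0|\tilde{\mathbf w}(0))\,dx .
\]
\end{lemma}

\begin{proof}
We have $E(\mathbf w|\tilde{\mathbf w})=\frac12\rho|u-\tilde u|^2+p(\mathbf w|\tilde{\mathbf w})/\kappa$ and
\[
\mathbf f(\mathbf w|\tilde{\mathbf w})=\Big(0,\ \rho(u-\tilde u)\otimes(u-\tilde u)+p(\mathbf w|\tilde{\mathbf w})I,\ \rho(u-\tilde u)\log(\theta/\tilde\theta)\Big).
\]
Since $p=(\rho\theta)^\gamma$, the convexity of the power and the lower bound on $\theta$ give
\[
p(\mathbf w|\tilde{\mathbf w})\ge\gamma(\tilde\rho\tilde\theta)^{\gamma-1}\rho\big(\theta-\tilde\theta-\tilde\theta\log(\theta/\tilde\theta)\big)\ge C^{-1}\rho\log^2(\theta/\tilde\theta).
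\]
Hence $|\mathbf f(\mathbf w|\tilde{\mathbf w})|\le CE(\mathbf w|\tilde{\mathbf w})$.
The same bound with $\tilde{\mathbf w}=\mathbf w_*$, together with \eqref{energy} and convexity, puts $\mathbf w-\mathbf w_*$ and $\mathbf f(\mathbf w)-\mathbf f(\mathbf w_*)$ in $L^\infty_t(L^1+L^2)$.
We may therefore test \eqref{weak} with $\Lambda=DE(\tilde{\mathbf w})-DE(\mathbf w_*)$. Now
\[
E(\mathbf w|\tilde{\mathbf w})=E(\mathbf w|\mathbf w_*)-E(\tilde{\mathbf w}|\mathbf w_*)-\Lambda\cdot(\mathbf w-\tilde{\mathbf w}),
\qquad \Lambda_t=-\sum_iD\mathbf f_i(\tilde{\mathbf w})^T\p_i\Lambda ,
\]
and $\int E(\tilde{\mathbf w}|\mathbf w_*)\,dx$ is constant. With \eqref{energy} this yields
\[
\int E(\mathbf w|\tilde{\mathbf w})\,dx\,\Big|_0^t\le-\int_0^t\!\!\int\nabla\Lambda:\mathbf f(\mathbf w|\tilde{\mathbf w})\,dx\,dt-\int_{[0,t]\times\rr^d}E_S(\tilde{\mathbf w})\,d\mu .
\]
We discard the last term and apply Gr\"onwall's inequality.
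\end{proof}

The next lemma turns a sufficiently accurate approximate solution into an exact one.

\begin{lemma}\label{exact}
Let $U^a-U_*\in C^\infty([0,\tau];H^\infty)$, with $U^a$ taking values in a compact subset $\mathcal K$ of $\{\Pi>0,\ \theta>0\}$.
Suppose that $1+\|U^a-U_*\|_{H^{m+1}}\le\Lambda$, and that $U^a$ solves \eqref{classical} with a residual of $H^m$ norm at most $\eta$.
There is $C=C(\mathcal K,\tau)$ such that, if $\eta e^{2C\Lambda}\le1$, the smooth solution $U$ with $U(0)=U^a(0)$ exists on $[0,\tau]$ and $\|U-U^a\|_{H^m}\le\eta e^{C\Lambda}$.
\end{lemma}

\begin{proof}
The coefficients of \eqref{classical} are linear in $U$, and $\diag(\theta^{-1}I,(\kappa\Pi)^{-1},1)$ is a symmetrizer.
Let $\mathcal E$ be the associated $H^m$ norm of $U-U^a$. While $\mathcal E$ is small, the standard energy estimate gives $\mathcal E'\le C\Lambda\mathcal E+C\eta$.
The claim follows from Gr\"onwall's inequality and the continuation principle \cite[Chapter 2]{Ma}: a smooth solution persists as long as it stays Lipschitz with values in a compact set of states.
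\end{proof}

Finally, consider smooth functions of $(t,\xi,\omega)\in\rr\times\rr^d\times\mathbb T$, where $\mathbb T=\rr/2\pi\mathbb Z$.
In a multi-index $k=(k_0,k')$, the entry $k_0$ counts time derivatives and $k'$ counts derivatives in $(\xi,\omega)$.
Given radii $0<r_1\le r_0\le1$, put $r^k=r_0^{k_0}r_1^{|k'|}$ and $\langle k\rangle=1+|k|$. At each fixed time we define
\begin{equation}\label{norm}
|f|_l=\sum_k\langle k\rangle^l\,\frac{r^k}{k!}\,\|\p^kf(t)\|_{L^2(\rr^d\times\mathbb T)} .
\end{equation}

\begin{lemma}\label{algebra}
For any first derivative $\p$, including $\p_t$,
\[
|\p f|_l\le r_1^{-1}|f|_{l+1},\qquad |fg|_m\le Cr_1^{-m}|f|_m|g|_m .
\]
Let $c$ be holomorphic, with $|c|\le c_0$, on the polydiscs of radius $2r_0$ about the real points $(t,\xi,\omega)$. Then $|cf|_m\le Cc_0|f|_m$.
If $|c|\le c_0(1+|\xi|)^{-d}$ there, then $|c|_m\le Cc_0$. The constants depend only on $d$.
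\end{lemma}

\begin{proof}
The first inequality is a shift of index. Let $|\cdot|_{l,\infty}$ denote \eqref{norm} with $L^\infty$ in place of $L^2$.
The first inequality and Sobolev embedding give $|f|_{0,\infty}\le Cr_1^{-m}|f|_m$. By Leibniz's rule,
\[
|fg|_m\le C\big(|f|_m|g|_{0,\infty}+|f|_{0,\infty}|g|_m\big),\qquad |cf|_m\le|c|_{m,\infty}|f|_m .
\]
Cauchy's inequalities bound $|c|_{m,\infty}$ and $|c|_m$.
\end{proof}

\section{Proof of Loss of Regularity}\label{three}

\subsection{The accelerated flow}
Fix $s$, $\s$, $\delta$, $U_0$ and $B$ as in Theorem \ref{smooth}, with $B$ centered at the origin. We begin with three arbitrarily small changes of $U_0$ in $H^s$.
The first makes $U_0-U_*$ smooth and compactly supported. The other two use the fact that
\[
\|r\phi(\cdot/r)\|_{H^s}=O(r^{d/2+1-s})\to0\quad\text{as } r\to0,
\]
uniformly for $\phi$ in a bounded subset of $C_c^\infty$.

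The second change makes $U_0$ constant near the origin. The symmetry $(\Pi,\theta)\mapsto(c\Pi,\theta/c)$, which multiplies $\rho$ by a constant, lets us assume that $\theta_0=1$ there.
Fix $g>\sup\theta_0^{-1/2}|\nabla\Pi_0|$. Multiplying $x_1$ by a logarithmic cutoff gives $\phi\in C_c^\infty$ with $\phi=x_1$ near $0$ and $|\nabla\phi|\le3/2$.
The third change subtracts $g\,r\phi(x/r)$ from $\Pi_0$, with $r$ so small that this takes place where $U_0$ is constant.

Let $U^\flat$ be the smooth solution with the modified data, and let
\[
y=x-u_0(0)t-\tfrac12gt^2e_1 .
\]
By finite speed of propagation, $U^\flat-U_*$ has compact support, and there is $r_*>0$ such that for small $|t|$
\begin{equation}\label{base}
u^\flat=u_0(0)+gte_1,\qquad \Pi^\flat=\Pi_0(0)-gy_1,\qquad\theta^\flat=1\qquad\text{on }\{|y|\le r_*\}\subset B .
\end{equation}
Let $c_*$ exceed the sound speed in this region. We fix $\tau<\delta$ so small that $8c_*\tau<r_*$ and that, for $|t|\le4\tau$, \eqref{base} holds, $U^\flat(t)$ is as close to $U^\flat(0)$ in $L^\infty$ as we wish, and
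\begin{equation}\label{gmax}
(\theta^\flat)^{-1/2}|\nabla\Pi^\flat|\le2g\qquad\text{on }\rr^d .
\end{equation}

Fix $\ee\in(0,1/2)$ with $\ee(d-1)/2<d/2+1-s$. Let $n$ be a large integer depending only on $d$, and fix $M>(2d+1)n/\s$. For small $h$, set
\begin{equation}\label{param}
\lambda=h^{-M},\quad \Gamma=\frac m\tau\log\lambda,\quad G=\frac{\Gamma^2}{g},\quad \beta=\frac\Gamma g,\quad a(t)=h^ne^{\Gamma(t-\tau)} .
\end{equation}
The fingers will have frequency $\lambda$ and amplitude $a(t)$. Note that $a(0)=h^n\lambda^{-m}$.

From now on, constants $C$ may depend on all the fixed parameters, but not on $h$ or $t$. We write
\[
A\preceq A'\quad\text{if}\quad A\le Ch^{-c}A'\ \text{ with an exponent $c$ that depends only on $d$.}
\]
Only finitely many such exponents occur, and none depends on $n$ or $M$. We take $n$ greater than twice all of them.

The proof of Theorem \ref{smooth} has four steps.
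\begin{enumerate}
\item We add to $U^\flat$ an entropy layer of gradient $G$, solving \eqref{classical} to any order in $h$ (Section \ref{slayer}).
\item We write the equations for a perturbation of the layer so that the nonlinear terms contain no derivative across the fingers (Section \ref{ssym}).
\item We solve them, up to a doubly exponentially small error, with bounds uniform in $\lambda$ (Section \ref{suniform}).
\item We show that the oscillation has amplitude $a(t)$ (Section \ref{sgrowth}), and pass to exact solutions (Section \ref{sloss}).
\end{enumerate}

\subsection{Approximate solutions}\label{slayer}
Write $y=(y_1,y_\perp)$ and $L=h^{1-\ee}$. Choose $\psi\in C_c^\infty(\rr)$ with $|\psi''|\le1=\psi''(0)$, and a cutoff $\varphi$ supported in the unit ball of $\rr^{d-1}$ with $0\le\varphi\le1=\varphi(0)$.

\begin{proposition}\label{layer}
For every $N$ there is a smooth function $\bar U$ on $[-3\tau,4\tau]\times\rr^d$, with $\bar U-U^\flat$ supported in $\{|y|<r_*\}$, that has the following properties.

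\emph{(a)} The last equation of \eqref{classical} holds exactly. The residuals of the other two, and their derivatives of order at most $N$, are $O(h^N)$.

\emph{(b)} $|\p^k_{t,x}(\bar U-U^\flat)|\le C_kh^{1-|k|}|\log h|^{C_k}$ for all $k$, and $\|\bar U(0)-U^\flat(0)\|_{H^s}\to0$.

\emph{(c)} On $\{|y|\le r_*\}$, the functions
\[
\nabla\bar u,\qquad\nabla\bar\Pi+ge_1,\qquad\nabla\bar\theta+G\psi''(y_1/h)\varphi(y_\perp/L)e_1
\]
are $O(h^{\ee/2})$.
\end{proposition}

\begin{proof}
In this proof we use the coordinates $(t,y)$, $|t|\le4\tau$, and put $\bar U=U^\flat+(v,q,b)$. By \eqref{base}, we need $b_t+v\cdot\nabla b=0$, and the other two residuals are
\begin{align*}
\mathcal R_1&=v_t+v\cdot\nabla v+(1+b)\nabla q-gbe_1,\\
\mathcal R_2&=q_t-gv_1+v\cdot\nabla q+\kappa(\Pi^\flat+q)\dv v .
\end{align*}
Write $f=\mathcal O(\eta)$ if, for every multi-index $k$,
\[
\sup_t\big\|\p_t^{k_0}(h\p_1)^{k_1}(L\p_\perp)^{k_\perp}f\big\|_{L^2}\le C_k|\log h|^{C_k}\,\eta\,(hL^{d-1})^{1/2} .
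\]
Sobolev embedding in the variables $(y_1/h,y_\perp/L)$ gives the same bounds in $L^\infty$ without the last factor. Hence $\mathcal O(\eta)\,\mathcal O(\eta')=\mathcal O(\eta\eta')$.

We start from the hydrostatic layer
\[
v^0=0,\qquad b^0=-Gh\,\psi'(y_1/h)\varphi(y_\perp/L),\qquad q^0=-gGh^2\psi(y_1/h)\varphi(y_\perp/L).
\]
Since $\p_1q^0=gb^0$, it satisfies the case $l=1$ of the following hypothesis:
$(v,q,b)$ is supported in the cone $|y|\le2L+c_*(t+4\tau)$, the function $b$ solves the transport equation with $b(0)=b^0$,
\begin{equation}\label{ind}
v,\ q,\ b-b^0=\mathcal O(h^{1+\ee}),\qquad\nabla q,\ \dv v=\mathcal O(h),
\end{equation}
and $\mathcal R_1,\mathcal R_2=\mathcal O(h^{1+l\ee})$ for $t\ge t_l=-3\tau-\tau/l$. For small $h$ the cone lies inside $\{|y|<r_*\}$.

Assume the hypothesis for $l$, and put $\eta=h^{1+l\ee}$. Let $\chi_l(t)$ be smooth, equal to $0$ for $t\le t_l$ and to $1$ for $t\ge t_{l+1}$.
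With zero data at $t=-4\tau$, solve the acoustic system
\[
\tilde v_t+\nabla\tilde q=-\chi_l\mathcal R_1,\qquad
(\kappa\Pi^\flat)^{-1}\big(\tilde q_t-g\tilde v_1+\chi_l\mathcal R_2\big)+\dv\tilde v=0 .
\]
It is symmetric hyperbolic, and its solution is supported in the same cone. The derivatives $\p_t$ and $\p_\perp$ commute with it.
Commuting with $(h\p_1)^{k_1}$ produces only terms in which fewer factors $h\p_1$ fall on $\tilde q_t$ or $\tilde v_1$.
The energy estimate and induction on $k_1$ therefore give $\tilde v,\tilde q=\mathcal O(\eta)$. The equations then give $\nabla\tilde q,\dv\tilde v=\mathcal O(\eta)$.

Next solve
\[
\tilde b_t+(v+\tilde v)\cdot\nabla\tilde b=-\tilde v\cdot\nabla b,\qquad\tilde b(0)=0,
\]
so that $b+\tilde b$ is transported by $v+\tilde v$. In the rescaled variables this velocity is $\mathcal O(h^\ee)$. Also $\nabla b=\mathcal O(1)$.
Hence $\tilde b=\mathcal O(\eta)$, and $b$ and $\tilde b$ are supported in $|y|\le2L$. In divergence form the equation reads
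\[
\tilde b_t=-\dv\Phi+\tilde b\dv(v+\tilde v)+b\dv\tilde v,\qquad\Phi=(v+\tilde v)\tilde b+\tilde vb=\mathcal O(h\eta).
\]
The last two terms in the equation are $\mathcal O(h\eta)$, and $\p_\perp\Phi=\mathcal O(h^\ee\eta)$. Consequently $q^\sharp=-g\int_0^t\Phi_1\,dt'$ satisfies
\[
q^\sharp=\mathcal O(h\eta),\qquad\nabla q^\sharp=\mathcal O(\eta),\qquad\nabla q^\sharp-g\tilde be_1=\mathcal O(h^\ee\eta).
\]

Replace $(v,q,b)$ by $(v+\tilde v,\,q+\tilde q+q^\sharp,\,b+\tilde b)$. This preserves \eqref{ind} and the support condition. For $t\ge t_{l+1}$ the new residuals are
\begin{gather*}
(v+\tilde v)\cdot\nabla\tilde v+\tilde v\cdot\nabla v+(b+\tilde b)\nabla(\tilde q+q^\sharp)+\tilde b\nabla q+(\nabla q^\sharp-g\tilde be_1),\\
q^\sharp_t+(v+\tilde v)\cdot\nabla(\tilde q+q^\sharp)+\tilde v\cdot\nabla q+\kappa(\tilde q+q^\sharp)\dv(v+\tilde v)+\kappa q\dv\tilde v .
\end{gather*}
Each term is $\mathcal O(h^\ee\eta)$, which completes the induction.

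A large value of $l$ gives (a). The pointwise bounds in (b) and (c) follow from \eqref{ind}. By interpolation,
\[
\|(v,q,b)(0)\|_{H^s}\le C|\log h|^Ch^{1-s}(hL^{d-1})^{1/2},
\]
and this tends to zero by the choice of $\ee$.
\end{proof}

We now pass to Lagrangian coordinates and make the approximate solution analytic. Let $\bar X(t,\alpha)$ be the flow of $\bar u$, with $\bar X(0,\alpha)=\alpha$.
Put $\bar P=\bar\Pi(t,\bar X)$ and $\bar\Theta=\bar\theta(t,\bar X)=\bar\theta(0,\alpha)$. The functions
\begin{equation}\label{three-f}
\bar X-\alpha,\qquad\bar P-\Pi_*,\qquad\bar\Theta-\theta_*
\end{equation}
are supported in a fixed ball in $\alpha$. Since $\nabla\bar u$ is bounded, part (b) and Gr\"onwall's inequality show that their derivatives of order $l$ are $O(h^{-l})$.

Extend them to all $t\in\rr$ by composing with a fixed smooth map $\rr\to[-3\tau,4\tau]$ that has bounded derivatives and is the identity on $[-5\tau/2,3\tau]$.
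Then convolve them in $(t,\alpha)$, at scale $h^2$, with a real kernel whose Fourier transform is in $C_c^\infty$ and equals $1$ near $0$.
This defines $X$, $P$ and $\Theta$, and we put $F=\nabla X$ and $\ell=\log\det F$.

All moments of positive order of the kernel vanish. The convolution therefore changes each derivative of \eqref{three-f} by $O(h^{N'}(1+|\alpha|)^{-d})$, for every $N'$.
In particular, $X(t,\cdot)$ is a uniformly bi-Lipschitz diffeomorphism. For real $(t,\alpha)$ we have
\begin{gather}
F^{\pm1},\ P^{\pm1},\ \Theta^{\pm1},\ F_t,\ P_t,\ \nabla P,\ \nabla\ell=O(1),\qquad\Theta_t=0,\label{bounds}\\
\beta\,\Theta^{-1/2}|F^{-T}\nabla P|+\beta^{-1}\Theta^{1/2}|F^{-T}\nabla\Theta|\le2\Gamma+C .\label{sharp}
\end{gather}
The bound on $\nabla\ell$ holds because, by (a), $\bar P^{1/\kappa}\det\nabla\bar X$ is constant in time up to an error that is small in $C^1$.
Inequality \eqref{sharp} follows from (c) and $\beta g=G/\beta=\Gamma$ where $|y|\le r_*$, and from \eqref{gmax} elsewhere. Also by (c),
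\begin{equation}\label{center}
F-I,\ \ F_t,\ \ \Theta-1,\ \ \nabla P+ge_1,\ \ \nabla\Theta+Ge_1=O(h^{\ee/2})\qquad\text{at }\alpha=0 .
\end{equation}

Let $\Omega(\varrho)$ be the set of complex $(t,\alpha)$ with $\operatorname{Re}t\le2\tau$ whose coordinates have imaginary parts at most $\varrho$ in modulus.
The mollified functions are entire, and are $O((1+|\alpha|)^{-d})$ within distance $Ch^2$ of the real points.
By Cauchy's inequalities, $F^{\pm1}$, $P^{\pm1}$ and $\Theta^{\pm1}$ are bounded on $\Omega(h^5)$. There the Lagrangian residual
\[
R=(R_1,R_2)=\big(F^TX_{tt}+\Theta\nabla P,\ \ P_t+\kappa P\ell_t\big)
\]
is holomorphic and $O(h^{-4}(1+|\alpha|)^{-d})$. For real $t\in[-5\tau/2,3\tau]$, part (a) makes any fixed number of its derivatives smaller than any fixed power of $h$.
Taylor's formula about the real points now shows that, for any prescribed $N'$, we can choose $N$ so that
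\begin{equation}\label{res}
|R|\le h^{N'}(1+|\alpha|)^{-d}\qquad\text{on }\Omega(h^6)\cap\{\operatorname{Re}t\ge-9\tau/4\}.
\end{equation}
We take $N'=2(n+4mM)$.

\subsection{Symmetrized system}\label{ssym}
We look for a solution of \eqref{classical} in the form
\begin{equation}\label{ansatz}
u(t,X)=X_t+Fv,\qquad\Pi(t,X)=P+q,\qquad\theta(t,X)=\Theta+\beta b ,
\end{equation}
with a new unknown $V=(v,q,b)$ that depends on $(t,\alpha)$. The material derivative becomes $D=\p_t+v\cdot\nabla$, and $\dv_xu=\ell_t+\dv v+v\cdot\nabla\ell$.
Multiplying the three equations by $\theta^{-1}F^T$, $(\kappa\Pi)^{-1}$ and $\beta^{-1}$, we obtain
\begin{equation}\label{pert}
\begin{aligned}
&\frac{F^TF}{\theta}Dv+\nabla q+\frac{2F^TF_tv+F^T(v\cdot\nabla F)v+\beta b\nabla P}{\theta}+\frac{R_1}{\theta}=0,\\
&\frac{Dq}{\kappa\Pi}+\dv v+v\cdot\Big(\nabla\ell+\frac{\nabla P}{\kappa\Pi}\Big)+\frac{q\,\ell_t}{\Pi}+\frac{R_2}{\kappa\Pi}=0,\\
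&Db+\beta^{-1}v\cdot\nabla\Theta=0 .
\end{aligned}
\end{equation}
We abbreviate this as
\begin{equation}\label{short}
\mathsf A\,DV+\mathsf LV+\mathsf BV+\mathsf CR=0,\qquad\mathsf LV=(\nabla q,\dv v,0),
\end{equation}
where $\mathsf A$, $\mathsf B$ and $\mathsf C$ are matrix functions of $(t,\alpha,V)$. A subscript $0$ will denote their values at $V=0$. Thus
\[
\mathsf A_0=\diag\big(\Theta^{-1}F^TF,\ (\kappa P)^{-1},\ 1\big)
\]
is uniformly positive. By \eqref{bounds}, the only large entries of $\mathsf B_0$ are those that couple $v$ and $b$.
Since $|b||Fv|\le\frac12\Theta^{1/2}\mathsf A_0V\cdot V$, inequality \eqref{sharp} gives
\begin{equation}\label{rate}
|\mathsf B_0V\cdot V|\le(\Gamma+C)\,\mathsf A_0V\cdot V .
\end{equation}
It is essential that the coefficient of $\Gamma$ here is one.

The perturbation will oscillate in $\alpha_d$, so we must remove $\p_{\alpha_d}$ from the nonlinear terms.
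A prime on a vector or gradient denotes its first $d-1$ components. Introduce coordinates $\xi$ by $\alpha=\xi+Y(t,\xi)e_d$, where
\begin{equation}\label{aux}
Y_t=w,\qquad\zeta=\nabla'Y,\qquad j=\p_*Y,\qquad v_d=w+\zeta\cdot v' ,
\end{equation}
and for the moment $\p_*=\p_{\xi_d}$. The chain rule gives
\begin{equation}\label{chain}
\begin{gathered}
\p_{\alpha_d}=(1+j)^{-1}\p_*,\qquad\nabla'_\alpha=\nabla'-\zeta\,\p_{\alpha_d},\qquad D=\p_t+v'\cdot\nabla',\\
(1+j)\dv_\alpha v=\nabla'\cdot v'+\p_*w+\nabla'\cdot(jv') ,
\end{gathered}
\end{equation}
where we used $\p_*\zeta=\nabla'j$. Our unknowns are now
\[
W=(v',w,q,b),\qquad H=(Y,\zeta,j),\qquad Z=(W,H).
\]
In \eqref{short}, add $\zeta$ times row $d$ to the first $d-1$ rows, and then multiply rows $d$ and $d+1$ by $1+j$.
Let $\mathsf M(\zeta,j)$ be the matrix of these operations, so that $\mathsf M(0,0)=I$. By \eqref{chain}, the system becomes
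\begin{equation}\label{straight}
\mathsf L_*W+\big(0,\nabla'\cdot(jv'),0\big)+\mathsf M\big[\mathsf A(\p_t+v'\cdot\nabla')V+\mathsf BV+\mathsf CR\big]=0 .
\end{equation}
Here the coefficients are evaluated at $\alpha=\xi+Ye_d$, and
\[
\mathsf L_*W=(\nabla'q,\ \p_*q,\ \nabla'\cdot v'+\p_*w,\ 0).
\]

The derivative $\p_*$ appears in \eqref{straight} only through $\mathsf L_*$. We now let $Z$ depend also on $\omega\in\mathbb T$, and redefine
\[
\p_*=\p_{\xi_d}+\lambda\p_\omega .
\]
Setting $\omega=\lambda\xi_d$ in a solution of \eqref{aux} and \eqref{straight} gives a solution of these equations in their original meaning.
The operator $\mathsf L_*$ is skew-adjoint on $L^2(\rr^d\times\mathbb T)$ and commutes with all derivatives.

Taylor's formula in $Z$ turns \eqref{straight} into
\begin{equation}\label{true}
\mathsf A_0W_t+\mathsf L_*W+\mathsf B_0W=-\mathsf C_0R+\mathcal Q(Z),\qquad\mathcal Q(Z)=\sum_{|k|\le1}Q_k(t,\xi,Z)\,\p^kZ ,
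\end{equation}
with $\mathsf A_0$, $\mathsf B_0$, $\mathsf C_0$ and $R$ evaluated at $(t,\xi)$.
The $Q_k$ are holomorphic on $\Omega(h^7)\times\{|Z|\le h^7\}$, and by Cauchy's inequalities
\begin{equation}\label{Q}
|Q_k(t,\xi,Z)|\preceq|Z|+\sup_{|\operatorname{Im}\alpha|\le h^6}|R(t,\alpha)| .
\end{equation}

\subsection{Uniformity of the Estimates}\label{suniform}
Arbitrary data for \eqref{true} would excite sound waves whose $l$-th time derivatives carry a factor $\lambda^l$. To avoid this, we start at $t=-\infty$ and switch the equation on analytically.

Let $\chi_*$ be smooth and nondecreasing, equal to $0$ for $t\le-2\tau$ and to $1$ for $t\ge-3\tau/2$.
Let $\chi$ be its convolution with the probability density $ch^{-1}e^{-\cosh(t/h)}$.
Then $\chi$ and $\chi'$ are holomorphic and uniformly bounded for $|\operatorname{Im}t|\le h$, and $0\le\chi\le1$, $\chi'\ge0$ on the real axis. In the same strip, for some $c>0$,
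\begin{equation}\label{chi}
\begin{aligned}
|\chi|+|\chi'|&\le\exp(-e^{c|t|/h})&&\text{if }\operatorname{Re}t\le-9\tau/4,\\
|1-\chi|+|\chi'|&\le\exp(-e^{c/h})&&\text{if }\operatorname{Re}t\ge-5\tau/4 .
\end{aligned}
\end{equation}

Let $\mathbf e$ be the vector whose $v_1$ and $b$ components are $1$ and whose other components vanish. Note that $v_1$ is a component of $v'$, since $d\ge2$. Put
\begin{gather*}
\mathcal A=\chi\mathsf A_0+(1-\chi)I,\qquad \mathcal B=\chi\mathsf B_0,\\
f_0=a(t)\chi'(t-\tau)e^{-|\xi|^2}\cos\omega\ \mathbf e-\chi\mathsf C_0R .
\end{gather*}
We will solve, for $-\infty<t\le\tau$,
\begin{equation}\label{modified}
\mathcal AW_t+\mathsf L_*W+\mathcal BW=f_0+\chi\mathcal Q(Z),\qquad H=\int_{-\infty}^t(w,\nabla'w,\p_*w)\,dt' .
\end{equation}
The second equation gives the relations among $w$, $Y$, $\zeta$ and $j$ in \eqref{aux}.
For $t\ge0$, the first differs from \eqref{true} only by terms that carry a factor $O(\exp(-e^{c/h}))$.

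We use the norms \eqref{norm} with the radii
\[
r_0(t)=h^{15}\exp\Big(-\int_{-\infty}^t\nu\,dt'\Big),\qquad r_1=h^8r_0,\qquad\nu(t)=\frac{C_0}{1+t^2},
\]
where $C_0\ge1$ is a constant chosen below. Note that $r_1^{-1}\preceq1$. For another constant $C_1$, put
\[
a_1(t)=e^{C_1t}a(t),\qquad a_2(t)=(1+t^2)a_1(t),\qquad\|f\|=\int_{-\infty}^\tau\frac{|f|_m}{a_1}\,dt .
\]
The real-valued smooth functions with $\|f\|<\infty$ form a Banach space.

\begin{proposition}\label{linear}
For suitable $C_0$ and $C_1$ there is a linear map $f\mapsto Z=\mathcal Tf$ such that $\mathcal AW_t+\mathsf L_*W+\mathcal BW=f$, the function $H$ is given by \eqref{modified}, and
\begin{equation}\label{Test}
\sup_{t\le\tau}\frac{|Z|_m}{a_2}+\int_{-\infty}^\tau\frac{|Z|_{m+1}}{(1+t^2)\,a_2}\,dt\preceq\|f\| .
\end{equation}
\end{proposition}

\begin{proof}
The matrix $\mathcal A$ is uniformly positive, and \eqref{rate} holds for $\mathcal A$ and $\mathcal B$.
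By \eqref{bounds} and \eqref{chi}, $|\mathcal A_t|\le C(1+t^2)^{-1}$ at real points.
On $\Omega(h^7)$ we have $|\mathcal A-I|\le C(1+|t|^2)^{-1}$ and $|\mathcal B|\le Ch^{-5}$.

Let $\iota$ be the multi-index of $\p_t$. Put $A_l=r^l\|\p^l\mathcal A\|_{L^\infty}/l!$, and define $B_l$ from $\mathcal B$ in the same way.
We use the bound on $\mathcal A_t$ for $A_\iota$, and Cauchy's inequalities for all the other terms. This gives
\begin{equation}\label{coef}
\frac1{r_0}\sum_{l\ne0}\langle l\rangle^mA_l\le\frac{C}{1+t^2}\Big(1+\frac{r_1}{r_0h^7}+\frac{r_0}{h^{14}}\Big)\le\frac{C}{1+t^2},
\qquad\sum_{l\ne0}\langle l\rangle^mB_l\le C,
\end{equation}
with constants independent of $C_0$.

\smallskip\noindent{\bf Estimate of $W$.}
Let $E_k=r^k\|\mathcal A^{1/2}\p^kW\|_{L^2}/k!$ and $f_k=r^k\|\p^kf\|_{L^2}/k!$.
Apply $\p^k$ to the equation and take the inner product with $\p^kW$. The operator $\mathsf L_*$, and with it $\lambda$, drops out. By Leibniz's rule and \eqref{rate},
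\[
E_k'\le(\Gamma+C-\nu|k|)E_k+Cf_k+C\sum_{0<l\le k}\Big(\frac{A_l}{r_0}\,|k-l+\iota|\,E_{k-l+\iota}+B_lE_{k-l}\Big).
\]
Multiply by $\langle k\rangle^m$ and sum over $|k|\le k_*$. No index of length greater than $k_*$ appears on the right, and $\langle k\rangle\le\langle l\rangle\langle k-l\rangle$.
By \eqref{coef}, the terms containing $A_l$ contribute at most $C(1+t^2)^{-1}\sum\langle k\rangle^m|k|E_k$, which is absorbed if $C_0$ is large.
For a suitable $C_1\ge1$, independent of $k_*$, we get
\[
\frac d{dt}\sum\langle k\rangle^mE_k+\frac1{1+t^2}\sum\langle k\rangle^{m+1}E_k\le(\Gamma+C_1-1)\sum\langle k\rangle^mE_k+C\sum\langle k\rangle^mf_k .
\]
If $f$ and $W$ vanish for large negative $t$, we divide by $a_1$ and integrate to obtain
\begin{equation}\label{West}
\sup_{t\le\tau}\frac{|W|_m}{a_1}+\int_{-\infty}^\tau\frac{|W|_{m+1}}{(1+t^2)\,a_1}\,dt\le C\|f\| ,
\end{equation}
with all norms truncated at order $k_*$.

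For general $f$, solve the symmetric hyperbolic system with source $\chi_*(t+T)f$ and zero data in the past.
As $T\to\infty$, these sources converge to $f$ in every truncated norm, so the solutions converge as well.
The limit $W$ satisfies the truncated form of \eqref{West} for every $k_*$, and hence \eqref{West} itself.

\smallskip\noindent{\bf Estimate of $H$.}
The $q$ row of the equation reads
\[
\p_*w=[f-\mathcal AW_t-\mathcal BW]_q-\nabla'\cdot v' .
\]
So Lemma \ref{algebra} gives $|H_t|_m\preceq|W|_{m+1}+|f|_m$, with no factor $\lambda$. From the definition of the norms,
\[
\frac d{dt}|H|_m+\nu|H|_{m+1}\le\nu|H|_m+|H_t|_m .
\]
For small $h$ we have $a_2'/a_2\ge\Gamma\ge\nu$. We divide by $a_2$ and integrate, again working first with truncated sums.
Together with \eqref{West}, this gives \eqref{Test}.
\end{proof}

\begin{proposition}\label{nonlinear}
Problem \eqref{modified} has a smooth solution with $|Z|_m\preceq a_2$. Moreover, for $t\le\tau$,
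\begin{align}
\|\p^kZ\|_{L^2\cap L^\infty}&\preceq a_2&&(|k|\le m+3),\label{Zest}\\
\|\p^k\p_*(q,w,Y)\|_{L^\infty}+\lambda\|\p^k\p_\omega(q,w,Y)\|_{L^\infty}&\preceq a_2&&(|k|\le1).\label{polar}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{res}, \eqref{chi} and the choice of $N'$,
\[
|\chi R|\le a_1(\operatorname{Re}t)^2(1+|\alpha|)^{-d}\qquad\text{on }\Omega(h^6).
\]
Lemma \ref{algebra} then gives $\|f_0\|\le C$, and \eqref{Q} gives $|\chi Q_k|\preceq|Z|+a_1$.

We solve $f=f_0+\chi\mathcal Q(\mathcal Tf)$ in the ball $\|f\|\le2\|f_0\|$. Let $f$ and $\tilde f$ lie in this ball, and put $Z=\mathcal Tf$ and $\tilde Z=\mathcal T\tilde f$.
Then $|Z|_m+|\tilde Z|_m\preceq a_2\le Ch^n$.
Expand $\chi Q_k$ in powers of $Z$, and bound the coefficients by Cauchy's inequalities.
The series converges under the product estimate of Lemma \ref{algebra}, because $h^{-7}r_1^{-m}|Z|_m\preceq h^n$. We obtain
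\[
|\chi\mathcal Q(Z)-\chi\mathcal Q(\tilde Z)|_m\preceq a_2\,|Z-\tilde Z|_{m+1}+|Z-\tilde Z|_m\,|\tilde Z|_{m+1} .
\]
Divide by $a_1$, integrate, and use both parts of \eqref{Test}:
\[
\|\chi\mathcal Q(Z)-\chi\mathcal Q(\tilde Z)\|\preceq\sup_{t\le\tau}\frac{(1+t^2)a_2^2}{a_1}\ \|f-\tilde f\|\le Ch^n\|f-\tilde f\| .
\]
Since $\mathcal Q(0)=0$, the choice of $n$ makes our map a contraction of the ball for small $h$. Its fixed point gives the solution.

The bound on $|Z|_m$ and Sobolev embedding imply \eqref{Zest}.
Rows $d$ and $d+1$ of \eqref{modified} express $\p_*q$ and $\p_*w$ without any factor $\lambda$, and $\p_*Y=j$. Since $\lambda\p_\omega=\p_*-\p_{\xi_d}$, we get \eqref{polar}.
\end{proof}

\subsection{Growth of the oscillation}\label{sgrowth}
Formulas \eqref{ansatz} and \eqref{aux}, with $\alpha=\xi+Ye_d$, define $u$, $\Pi$, $\theta$ and $\rho$ as functions of $(t,\xi,\omega)$. For any such function put
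\[
\hat\phi(t)=\frac1\pi\int_0^{2\pi}\phi(t,0,\omega)\cos\omega\,d\omega .
\]

\begin{lemma}\label{growth}
There is $c>0$ such that $|\hat\rho(t)|\ge ca(t)$ and $|\hat u_1(t)|\ge ca(t)$ for $0\le t\le\tau$.
\end{lemma}

\begin{proof}
Let $\mathbf y=(\hat v',\hat b)$. Let $\mathcal A^\sharp$ and $\mathcal B^\sharp$ be the corresponding principal submatrices of $\mathcal A$ and $\mathcal B$ at $\xi=0$.
We take the cosine coefficient of the $v'$ and $b$ rows of \eqref{modified}. The term $\chi\mathsf C_0R$ does not depend on $\omega$ and contributes nothing.
The terms linear in $q$ and $w$ are $\preceq a_2/\lambda$ by \eqref{polar}, and $|\chi\mathcal Q(Z)|\preceq a_2^2$. Hence
\[
\mathcal A^\sharp\mathbf y'+\mathcal B^\sharp\mathbf y=a(t)\chi'(t-\tau)\,\mathbf e+\mathbf r,\qquad|\mathbf r|\preceq h^na_2 .
\]

Let $\mathsf S(t,t')$ be the propagator of the homogeneous equation. The energy estimate used in Proposition \ref{linear} gives
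\[
|\mathsf S(t,t')|\le Ce^{(\Gamma+C_1-1)(t-t')}\qquad(t'\le t\le\tau).
\]
Since $|\mathbf y|\preceq a_2$, Duhamel's formula holds from $-\infty$. For $0\le t\le\tau$, the contribution of $\mathbf r$ is $\preceq h^na(t)$, which is $o(a(t))$.
By \eqref{chi}, the contribution of the first source term from times $t'\le-5\tau/4$ is also $o(a(t))$.

For $t\ge-5\tau/4$, equations \eqref{center}, \eqref{pert} and \eqref{chi} show that
\[
\mathcal A^\sharp=I+O(h^{\ee/3}),\qquad\mathcal B^\sharp=-\Gamma\mathsf J+O(h^{\ee/3}),
\]
where $\mathsf J$ exchanges the $v_1$ and $b$ components and annihilates the others. This matrix has norm one, and $\mathsf J\mathbf e=\mathbf e$.
Since $\Gamma h^{\ee/3}\to0$, Gr\"onwall's inequality gives
\[
\mathsf S(t,t')\,\mathcal A^\sharp(t')^{-1}\mathbf e=e^{\Gamma(t-t')}\big(\mathbf e+o(1)\big)\qquad(-5\tau/4\le t'\le t\le\tau).
\]
For $t\ge0$, the nonnegative function $\chi'(t'-\tau)$ has integral $1+o(1)$ over $[-5\tau/4,t]$. Therefore $\mathbf y(t)=a(t)(\mathbf e+o(1))$.

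Finally, expand $u_1$ and $\rho=\mathrm{const}\cdot\Pi^{1/\kappa}/\theta$ to first order in $Z$.
The remainders are $\preceq a^2$, and the contributions of $\hat q$, $\hat w$ and $\hat Y$ are $\preceq a/\lambda$. With \eqref{center} we get
\[
\hat u_1=a\,(1+o(1)),\qquad\hat\rho=-\rho_c\,\beta a\,(1+o(1)),
\]
where $\rho_c$, the value of $\rho$ at $\xi=0$ and $Z=0$, is bounded below. Since $\beta\ge1$, the lemma follows.
\end{proof}

\subsection{Loss of regularity}\label{sloss}

\begin{proof}[Proof of Theorem \ref{smooth}]
Write $\phi_\lambda(t,\xi)=\phi(t,\xi,\lambda\xi_d)$. Sobolev embedding in $\omega$ gives
\[
\|\phi_\lambda\|_{H^l(\rr^d)}\le C\lambda^l\|\phi\|_{H^{l+1}(\rr^d\times\mathbb T)} .
\]
Since $\nabla Y_\lambda=(\zeta,j)_\lambda=o(1)$, the map
\[
\Psi_t(\xi)=X\big(t,\xi+Y_\lambda(t,\xi)e_d\big)
\]
is a diffeomorphism of $\rr^d$, and it is bi-Lipschitz uniformly in $h$. For $0\le t\le\tau$, define
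\[
U^a(t,\Psi_t(\xi))=(u,\Pi,\theta)_\lambda(t,\xi).
\]
By \eqref{Zest} and Proposition \ref{layer}, $U^a\to U^\flat$ uniformly.
By \eqref{bounds}, \eqref{chain} and \eqref{polar}, $\nabla\Pi^a$ and $\dv u^a$ are uniformly bounded.

\smallskip\noindent{\bf The initial data.}
At $t=0$, \eqref{Zest} and \eqref{param} give
\[
\|Z_\lambda(0)\|_{H^m}+\|Z_\lambda(0)\|_{C^m}\preceq\lambda^ma(0)=h^n .
\]
Thus $\xi\mapsto\alpha$ is close to the identity in $C^m$, and the perturbation $(Fv,q,\beta b)$ in \eqref{ansatz} tends to zero in $H^m$.
The mollification errors are smaller than any power of $h$. So $\|U^a(0)-\bar U(0)\|_{H^m}\to0$, and Proposition \ref{layer}(b) shows that $U^a(0)\to U^\flat(0)$ in $H^s$.

\smallskip\noindent{\bf The actual solution.}
The norm $\|U^a-U_*\|_{H^{m+1}}$ is bounded by a power of $1/h$, which may now depend on $M$.
By \eqref{chi} and \eqref{modified}, $U^a$ solves \eqref{classical} on $[0,\tau]$ with a residual whose $H^m$ norm is at most $h^{-C}\exp(-e^{c/h})$.
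Lemma \ref{exact} provides a smooth solution $U^h$ on $[0,\tau]$ with $U^h(0)=U^a(0)$ and
\[
\sup_{0\le t\le\tau}\|U^h-U^a\|_{H^m}\le\exp\big(h^{-C}-e^{c/h}\big)\to0 .
\]
Since $H^m\subset C^1$, it remains only to show that the seminorms of $\rho^a$ and $u^a_1$ diverge.

\smallskip\noindent{\bf The lower bound.}
Let $\phi(t,\xi,\omega)$ be the profile of $\rho$ or of $u_1$, and let $\tau-1/\Gamma\le t\le\tau$. Then $|\hat\phi|\ge ch^n$ by Lemma \ref{growth}.
Let $K$ be a cube centered at $\xi=0$ whose side is comparable to $h^{2n}$ and is a multiple of $2\pi/\lambda$. Such a cube exists because $M>2n$.
Since $|\nabla_\xi\phi|\preceq1$, we have $\phi(t,\xi,\omega)=\phi(t,0,\omega)+o(h^n)$ on $K$.

Divide $K$ into cubes $K'$ of side $2\pi/\lambda$. On each of them $\cos\lambda\xi_d$ has mean zero, and so
\begin{align*}
ch^n|K'|&\le\Big|\int_{K'}\phi_\lambda\cos\lambda\xi_d\,d\xi\Big|\\
&\le\frac1{|K'|}\int_{K'}\!\int_{K'}|\phi_\lambda(\xi)-\phi_\lambda(\tilde\xi)|\,d\xi\,d\tilde\xi\le C\lambda^{-\s}[\phi_\lambda]_{\s,K'} .
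\end{align*}
Summation gives $[\phi_\lambda]_{\s,K}\ge c\lambda^\s h^{(2d+1)n}$. The map $\Psi_t$ is uniformly bi-Lipschitz and takes $K$ into $B$. Hence
\[
\min\Big\{\int_0^\tau[\rho^a]_{\s,B}\,dt,\ \int_0^\tau[u^a]_{\s,B}\,dt\Big\}\ge\frac c\Gamma\,h^{(2d+1)n-M\s},
\]
which tends to infinity by the choice of $M$.
\end{proof}

Our main theorem now follows from weak--strong stability and Baire's theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Let $k\ge2$ be an integer, and let $B$ be a ball of diameter at most one with rational center and radius.
Let $\mathcal F_{k,B}$ be the set of data in $\mathcal D$ that have an admissible weak solution on $(0,1/k)$ with $\theta\ge1/k$ and
\[
\min\Big\{\int_0^{1/k}[\rho]_{1/k,B}\,dt,\ \int_0^{1/k}[u]_{1/k,B}\,dt\Big\}\le k .
\]
Any datum for which the conclusion of the theorem fails belongs to one of these countably many sets.
As $\mathcal D$ is an open subset of a complete metric space, it suffices to show that each $\mathcal F_{k,B}$ is nowhere dense.

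Take a nonempty open subset of $\mathcal D$. It contains the intersection of $\mathcal D$ with an $H^s$ ball about one of its points, for some $s<d/2+1$.
By Theorem \ref{smooth} with $\s=1/k$, it therefore contains the data of a smooth solution $U^h$ on an interval $[0,\tau]$, $\tau<1/k$, such that
\begin{equation}\label{large}
\int_0^\tau[\rho^h]_{1/k,B}\,dt>k,\qquad\int_0^\tau[u^h]_{1/k,B}\,dt>k .
\end{equation}

Suppose that $U^h(0)$ were a limit of data in $\mathcal F_{k,B}$, with corresponding solutions $\mathbf w_i$.
The data converge in $L^2\cap L^\infty$, so Lemma \ref{ws} gives $E(\mathbf w_i|\mathbf w^h)\to0$ in $L^1((0,\tau)\times\rr^d)$.
By strict convexity, a subsequence satisfies $\mathbf w_i\to\mathbf w^h$ almost everywhere. Then $\rho_i\to\rho^h$ and $u_i\to u^h$ almost everywhere.
By Fatou's lemma, one of the two integrals in \eqref{large} is at most $k$, a contradiction.
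Hence $U^h(0)$ lies outside the closure of $\mathcal F_{k,B}$, and this set is nowhere dense.
\end{proof}

\end{document}
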